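# The Breuil–Mézard conjecture and automorphy lifting in all regular weights for $\mathrm{GL}_2$ and $\mathrm{GL}_3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\in\{2,3\}$ and $p>n$. We prove the Breuil–Mézard conjecture for $\mathrm{GL}_n$ over every finite extension of $\mathbf Q_p$, for all regular Hodge types and all inertial types. We also prove a polarized automorphy lifting theorem whose only hypothesis at $p$ is that the representation is de Rham with distinct Hodge–Tate weights. For arbitrary $n$ we reduce both statements to potential diagonalizability in the single weight $\{0,\dots,n-1\}$. The main new ingredient is a maximum principle for slopes on the trianguline variety.

## 1. Introduction

### 1.1. Previous results

Taylor–Wiles patching propagates automorphy along irreducible components of local deformation rings. In the Fontaine–Laffaille range the crystalline deformation ring is formally smooth, so there is one component. Clozel–Harris–Taylor [CHT] proved this for $\mathrm{GL}_n$, and Booher–Levin [BL] extended it to reductive groups. In large weight there are many components, and the problem is to show that all are automorphic. The Breuil–Mézard conjecture [BM, EG1, EG2] is the local form of this problem.

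The best previous results are as follows.

- For $\mathrm{GL}_2(\mathbf Q_p)$ the conjecture is known by work of Kisin [Ki2], Paškūnas, Hu–Tan and Tung, which uses the $p$-adic Langlands correspondence.
- Barnet-Lamb–Gee–Geraghty–Taylor [BLGGT] prove automorphy lifting for potentially diagonalizable representations.
- In the minimal weight $\{0,\dots,n-1\}$, potential diagonalizability and the potentially crystalline Breuil–Mézard conjecture are known over every $p$-adic field for $n=2$, $p>2$ (Gee–Kisin [GK]) and for $n=3$, $p\ge5$ (Bartlett–Le Hung–Levin [BLL]).
- For general $n$ there are results for weights that are small relative to $p$; see [LLLM, FL, Bar].
- For $n=2$ in arbitrary weight, Matsumoto [Ma] treats $\mathbf Q_{p^2}$ under a genericity condition. Jiang [J1, J2] proves a classicality theorem for Hilbert modular varieties and deduces modularity theorems under hypotheses on the residual representation. Emerton–Gee–Pan–Zhu [EGPZ] construct global lifts on arbitrary local components, without proving their modularity.

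### 1.2. Results

Let $K/\mathbf Q_p$ be finite, and let $L/\mathbf Q_p$ be a large finite extension with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. Let $\bar r:G_K\to \mathrm{GL}_n(\mathbf F)$ be continuous. For a regular Hodge type $\lambda$, an inertial type $\tau$ and $?\in\{\mathrm{cr},\mathrm{ss}\}$, let $R^{?,\lambda,\tau}_{\bar r}$ be the potentially crystalline or potentially semistable lifting ring [Ki1]. Let $\sigma^?(\lambda,\tau)$ be the corresponding locally algebraic representation of $\mathrm{GL}_n(\mathcal O_K)$ [EG2, §8.2]. We write $e$ for Hilbert–Samuel multiplicity.

**Theorem A.** *Let $n\in\{2,3\}$ and $p>n$. For every $K$ and $\bar r$ there are integers $\mu_\sigma(\bar r)\ge0$, indexed by Serre weights, such that for all $?,\lambda,\tau$,*
$$e\big(R^{?,\lambda,\tau}_{\bar r}/\varpi\big)=\sum_\sigma\,[\overline{\sigma^?(\lambda,\tau)}:\sigma]\;\mu_\sigma(\bar r).$$
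*The geometric form of the conjecture on the Emerton–Gee stack also holds.*

We use the terminology of [BLGGT, §2.1]. In particular, "regular algebraic" means unramified almost everywhere and de Rham above $p$ with distinct labelled Hodge–Tate weights.

**Theorem B.** *Let $n\in\{2,3\}$ and $p>n$. Let $F$ be an imaginary CM field with $\zeta_p\notin F$, and let $(\rho,\mu)$ be an $n$-dimensional regular algebraic, totally odd, polarized $p$-adic representation of $G_F$. If $\bar\rho(G_{F(\zeta_p)})$ is adequate and $(\bar\rho,\bar\mu)$ is automorphic, then $(\rho,\mu)$ is automorphic.*

Suppose instead that $p\ge2(n+1)$ and that $\bar\rho|_{G_{F(\zeta_p)}}$ is irreducible. Then Theorem B and [BLGGT, Prop. 3.3.1] show that $\rho$ is potentially automorphic, with no residual automorphy hypothesis.

For general $n$, consider the following statement.

> $\mathrm{PD}(n,p)$: for every finite $K/\mathbf Q_p$, every $n$-dimensional potentially crystalline representation of $G_K$ with labelled Hodge–Tate weights $\{0,\dots,n-1\}$ at each embedding is potentially diagonalizable.

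**Theorem C.** *If $p\nmid 2n$ and $\mathrm{PD}(n,p)$ holds, then Theorems A and B hold for $(n,p)$, with $\mu_\sigma(\bar r)\in\mathbf Q_{\ge0}$.*

The statement $\mathrm{PD}(n,p)$ is [GK, Lemma 4.4.1] for $n=2$, $p>2$, and [BLL, Theorem 1.1] for $n=3$, $p\ge5$.

For $n=2$, Theorems A and B overlap with [Ma, J1, J2], whose methods are different. For $n=3$ we know of no earlier result that covers all components in unbounded weight. We do not prove $\mathrm{PD}(n,p)$ for $n\ge4$, nor potential diagonalizability in higher weight.

### 1.3. Method

The local argument is unconditional and works for every $n$. It has three steps.

1. Trianguline representations with bounded parameters stay within a bounded distance of the reduced Emerton–Gee stack (Theorem 3.1).
2. Hence each component of the trianguline variety is finite over a Fredholm hypersurface. It therefore contains points of minimal weight and almost minimal slope (Theorem 4.1).
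3. Such a point is either potentially crystalline or has a companion point whose slope is smaller by at least $1$. Slopes are nonnegative, so repeating the construction must stop (Theorem 4.2).

Automorphy then travels back along the resulting chain, by results of Breuil–Hellmann–Schraen.

The idea of moving to the boundary of weight space and changing components there is inspired by Liu–Wan–Xiao [LWX] and Newton–Thorne [NT], although we use no halo theorem. Step 1 is a Galois analogue of Pan's theorem on the analyticity of Hecke actions [Pa]. The reduced stack is used for a different finiteness statement in [EGPZ].

**Conventions.** The prime $p$ is odd, $d=[K:\mathbf Q_p]$, and $\pi$ is a uniformizer of $K$, with $\mathrm{val}(\pi)=1$. The cyclotomic character $\varepsilon$ has weight $1$. Points of rigid spaces are $\overline{\mathbf Q}_p$-points, and components are geometrically irreducible components. We enlarge $L$ when convenient.

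## 2. The trianguline variety

Let $R$ be the universal lifting ring of $\bar r$ and $\mathfrak X$ its rigid generic fibre. Put
$$\Delta=n^2+d\,n(n-1)/2 .$$
Let $\mathcal T$ and $\mathcal W$ be the spaces of continuous characters of $K^\times$ and $\mathcal O_K^\times$. For a tuple of integers $m=(m_\iota)$ indexed by the embeddings $\iota:K\to L$, put $z^m=\prod\iota^{m_\iota}$. Such characters are called algebraic.

Let $\mathcal R(\delta)$ be the rank one $(\varphi,\Gamma)$-module attached to $\delta\in\mathcal T$. We recall from [KPX, §§2.3, 6.2] that:

- $\mathrm{Hom}(\mathcal R(\delta),\mathcal R(\delta'))\ne0$ exactly when $\delta/\delta'=z^m$ with $m\ge0$;
- $H^2(\mathcal R(\delta))$ vanishes unless $\delta=\varepsilon z^m$ with $m\ge0$, in which case it has dimension one;
- a module of rank $i$ has Euler characteristic $-id$.

A representation $r$ is *trianguline with parameter* $\delta\in\mathcal T^n$ if $D_{\rm rig}(r)$ has an increasing filtration with graded pieces $\mathcal R(\delta_1),\dots,\mathcal R(\delta_n)$. The parameter is *regular* if no $\delta_i/\delta_j$ with $i\neq j$ equals $z^{-m}$ or $\varepsilon z^m$ with $m\ge0$. Let $U_{\rm tri}\subset\mathfrak X\times\mathcal T^n$ be the set of such pairs $(r,\delta)$ with $\delta$ regular. Its Zariski closure is $X_{\rm tri}=X_{\rm tri}(\bar r)$.

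We use three known results.

**(T1)** [BHS1, Théorème 2.6] The space $X_{\rm tri}$ is equidimensional of dimension $\Delta+nd$, and $U_{\rm tri}$ is Zariski open and dense in it.

**(T2)** [KPX, §6.3, especially Theorem 6.3.13; BHS1, Prop. 2.9] Let $(r,\delta)\in X_{\rm tri}$. The weights of the $\delta_i$ are the Sen weights of $r$, and
$$\mathrm{Hom}\big(\mathcal R(\delta_1\cdots\delta_i),\wedge^iD_{\rm rig}(r)\big)\ne0\quad\text{for all } i.$$
Moreover $r$ is trianguline with some parameter $\delta'$ for which all $\delta'_i/\delta_i$ are algebraic.

**(T3)** [BHS3, Corollary 3.7.10] Suppose that $\delta$ is locally algebraic with distinct weights at each embedding, and that neither $\delta_i/\delta_j$ nor $\varepsilon\delta_i/\delta_j$ is algebraic for $i\ne j$. Then $X_{\rm tri}$ is normal at $(r,\delta)$. In particular this point lies on only one component.

Define
$$a(\delta)=\prod_{i=1}^n(\delta_1\cdots\delta_i)(\pi),\qquad s(\delta)=\mathrm{val}\,a(\delta).$$
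Since $\wedge^iD_{\rm rig}(r)$ is étale, (T2) shows that each factor of $a$ has nonnegative valuation on $X_{\rm tri}$. For a component $Z$, put $s(Z)=\inf_Z s\ge0$.

**Lemma 2.1.** *Let $U\subset\mathcal T^n$ be an affinoid open. There are an affinoid $Y\to U$ and a triangulated family of $(\varphi,\Gamma)$-modules over $Y$ such that every triangulated module with parameter in $U$ is isomorphic to a fibre. There is also a locally constant integer $c$ on $Y$ with the following properties.*

1. *Every component of $Y$ has dimension at least $\dim U+c$.*
2. *The fibre over $\delta$ has local dimension at most $c+\#\{(j,i):j<i,\ H^2(\mathcal R(\delta_j/\delta_i))\ne0\}$.*

*Proof.* Start with $Y_1=U$ and $\mathcal D_1=\mathcal R(\delta_1)$. Suppose $\mathcal D_{i-1}$ has been constructed over $Y_{i-1}$. By [KPX, §4.4], the cohomology of $\mathcal D_{i-1}(\delta_i^{-1})$ is computed, compatibly with base change, by a complex $C^0\to C^1\to C^2$ of finite projective modules. After replacing $Y_{i-1}$ by the disjoint union of a finite affinoid cover, we may assume they are free.

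Let $Y_i$ be the space of cocycles in the unit ball of $C^1$. The tautological class defines an extension $\mathcal D_i$ of $\mathcal R(\delta_i)$ by $\mathcal D_{i-1}$. Scaling an extension class does not change the isomorphism class of the filtered module, so $Y=Y_n$ has the first property.

The space $Y_i$ is cut out by $\mathrm{rk}\,C^2$ equations in a ball of relative dimension $\mathrm{rk}\,C^1$. Its fibres over $Y_{i-1}$ have dimension $\mathrm{rk}\,C^1-\mathrm{rk}\,C^2+\dim H^2$. Take $c$ to be the sum over $i$ of $\mathrm{rk}\,C^1-\mathrm{rk}\,C^2$. ∎

**Lemma 2.2.** *If $r\in\mathfrak X$ is trianguline with parameter $\delta$, and no $\delta_i/\delta_j$ with $i\ne j$ is algebraic, then $(r,\delta)\in X_{\rm tri}$.*

*Proof.* Let $\mathcal E$ be the set of pairs $(i,j)$ with $\delta_i/\delta_j=\varepsilon z^m$ for some $m\ge0$. Modulo algebraic characters, the $\delta_i$ are distinct and $\varepsilon$ has infinite order. So the graph with edge set $\mathcal E$ is a disjoint union of paths.

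The characters $z^{-m}$ and $\varepsilon z^m$ with $m\ge0$ form a discrete subset of $\mathcal T$. Choose $U\ni\delta$ so small that a ratio $\delta'_i/\delta'_j$, for $\delta'\in U$, lies in this subset only if it equals $\delta_i/\delta_j$.

The locus in $U$ where this happens exactly for the pairs in $\mathcal E'\subset\mathcal E$ has codimension $(d+1)|\mathcal E'|$. The fibres of $Y$ over it have dimension at most $c+|\mathcal E'|$. Hence the points with regular parameter are dense in $Y$.

Let $y\in Y$ represent the given triangulation. By [KL1, Theorem 0.2], near $y$ the family comes from a family of Galois representations. Choose a basis specializing to the given basis of $r$. On a smaller neighbourhood the family is integral with reduction $\bar r$. We obtain a map to $\mathfrak X\times\mathcal T^n$ that sends a dense set into $U_{\rm tri}$ and sends $y$ to $(r,\delta)$. ∎

## 3. Boundedness of trianguline representations

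Let $\mathcal X$ be the Emerton–Gee stack of rank $n$ étale $(\varphi,\Gamma)$-modules. Its reduced substack $\mathcal X_{\rm red}$ is of finite type over $\mathbf F$ and has dimension $dn(n-1)/2$ [EG2, Theorem 6.5.1]. Let $I\subset R$ define the pullback of $\mathcal X_{\rm red}$ along $\mathrm{Spf}\,R\to\mathcal X$. This map is versal, and its self-product is the formal completion of $\mathrm{GL}_n$ over $R$ [EG2, Prop. 3.6.3]. As in the proof of [EG2, Theorem 4.8.14], it follows that
$$\dim R/I=\Delta. \tag{3.1}$$

**Theorem 3.1.** *Let $U\subset\mathcal T^n$ be an affinoid open. There is an integer $\ell$ such that $g(r)\in p\overline{\mathbf Z}_p$ for every $g\in I^\ell$ and every $r\in\mathfrak X$ that is trianguline with parameter in $U$.*

### 3.1. A lemma on invariant norms

The constant in the next lemma does not depend on the norm. This is what makes the later estimates uniform.

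**Lemma 3.2.** *Let $E'/E$ be a finite extension of complete nonarchimedean fields, and let $\gamma$ be an isometric automorphism of $E'$. Let $E'=E\oplus Q$ be a $\gamma$-stable decomposition into $E$-subspaces, with projection $\mathrm{pr}$ onto $E$. Suppose that $C>1$ satisfies*
$$|\mathrm{pr}f|\le C|f|\quad(f\in E'),\qquad |f|\le C|\gamma f-f|\quad(f\in Q). \tag{3.2}$$
*Let $M$ be an $E$-vector space with a semilinear action of $\gamma$ and a basis $b_1,\dots,b_n$ such that*
$$\gamma b_i\equiv c_ib_i \bmod (b_1,\dots,b_{i-1}),\qquad |c_i-1|<1/C.$$
*There is a constant $C_n$, depending only on $C$ and $n$, such that every $\gamma$-invariant ultrametric $E'$-vector space norm on $M'=E'\otimes_EM$ satisfies:*

*(a) $\|\mathrm{pr}\,x\|\le C_n\|x\|$ for $x\in M'$;*

*(b) $\|x\|\le C_n\|(\gamma-c)x\|$ for $x\in Q\otimes M$ and $c\in E$ with $|c-1|<1/C$.*

*Proof.* We use induction on $n$, with $C_0=1$. Put $B=C_{n-1}$ and $M_1=\langle b_1,\dots,b_{n-1}\rangle$. Let $\nu>0$ be the distance from $b_n$ to $M_1'$. Choose $y\in M_1'$ with $\|b_n+y\|\le2\nu$, and write $y=y_0+y_1$ with $y_0\in M_1$ and $y_1\in Q\otimes M_1$.

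The vector $(\gamma-c_n)(b_n+y)$ lies in $M_1'$ and has norm at most $2\nu$. Its component in $Q\otimes M_1$ is $(\gamma-c_n)y_1$. By (a) and (b) for $M_1$, we get $\|y_1\|\le2B^2\nu$. Therefore $b=b_n+y_0\in M$ satisfies $\|b\|\le2B^2\nu$.

Write $x=fb+x'$ with $f\in E'$ and $x'\in M_1'$. Since $|f|\nu\le\|x\|$, both terms have norm at most $2B^2\|x\|$. This gives (a) with $C_n=2CB^3$.

In (b) we have $f\in Q$ and $x'\in Q\otimes M_1$. Put $w=(\gamma-c)x$. Modulo $M_1'$ it equals $(c_n\gamma f-cf)b$, and
$$|c_n\gamma f-cf|=|\gamma f-f|\ge|f|/C.$$
Thus $\|fb\|\le2CB^2\|w\|$. It follows that $\|(\gamma-c)x'\|\le2CB^2\|w\|$, and so $\|x'\|\le2CB^3\|w\|$. ∎

### 3.2. A uniform bound modulo $p$

Let $K_\infty=K(\mu_{p^\infty})$, with residue field $\kappa$. Put $H=G_{K_\infty}$ and $\Gamma=G_K/H$. Let $\mathbf E=\kappa(\!(u)\!)\subset\mathbf C^\flat$ be the field of norms, and $\mathbf E^+=\kappa[\![u]\!]$.

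For a finite $\mathbf F_p[G_K]$-module $W$, put
$$D(W)=(W\otimes\mathbf E^{\rm sep})^H,\qquad D^+(W)=D(W)\cap(W\otimes\mathcal O_{\mathbf C^\flat}).$$
The functor $D$ is exact, and $D^+(W)$ is the largest $\varphi$-stable $\mathbf E^+$-lattice in $D(W)$. For a lattice $\mathfrak N$, write $\varphi^*\mathfrak N=\mathbf E^+\varphi(\mathfrak N)$.

Let $\gamma'\in\Gamma$ have infinite order and act trivially on $\mathbf E^+/u^2$. We say that $W$ is *$(h,\gamma')$-bounded* if $D(W)$ has a lattice $\mathfrak N$ with
$$u^h\mathfrak N\subset\varphi^*\mathfrak N\subset\mathfrak N,\qquad(\gamma'-1)\mathfrak N\subset u\mathfrak N .$$
This property passes to direct sums, submodules and quotients: take sums, intersections and images of lattices.

**Proposition 3.3.** *Let $U\subset\mathcal T^n$ be an affinoid open. There is a pair $(h,\gamma')$ with the following property. If $L'/L$ is finite, $V$ is an $L'$-representation that is trianguline with parameter in $U$, and $T\subset V$ is a stable $\mathcal O_{L'}$-lattice, then $T/pT$ is $(h,\gamma')$-bounded.*

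*Proof.* "Uniform" will mean independent of $L'$, $V$ and $T$. We assume that $L$ contains $W(\kappa)$.

**Step 1: period rings.** For $x=\sum p^i[x_i]\in W(\mathbf C^\flat)$ put $|x|_s=\sup_i p^{-i}|x_i|^s$. Let $\tilde{\mathbf A}^{(0,s]}$ be the subring on which these terms tend to zero, and let $\tilde{\mathbf A}^\dagger$ be the union of these rings. Let $\tilde{\mathbf B}^{(0,s]}$ be the Fréchet completion of $\tilde{\mathbf A}^{(0,s]}[1/p]$ for the norms $|\cdot|_{s'}$ with $s'\le s$. We have $|\varphi x|_s=|x|_{ps}$, and by [KL2, §5.2],
$$\tilde{\mathbf A}^\dagger\cap\tilde{\mathbf B}^{(0,1]}=\tilde{\mathbf A}^{(0,1]}. \tag{3.3}$$

For small $s$, let $\mathcal R^s\subset\tilde{\mathbf B}^{(0,s]}$ be the corresponding piece of the Robba ring of $K$. Put $\Lambda_j=\varphi^{-j}(\mathcal R^{p^{-j}})$, with the norm $|\cdot|=|\cdot|_1$. Let $\xi=[(1,\zeta_p,\zeta_{p^2},\dots)]$. For $j\ge m\gg0$,
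$$\Lambda_j=\bigoplus_{0\le i<p^{j-m}}\xi^{i/p^j}\Lambda_m=\Lambda_m\oplus Q_{m,j},$$
where $Q_{m,j}$ is the sum of the terms with $i\ne0$. The projection onto $\Lambda_m$ is Tate's normalized trace.

The Tate–Sen estimates [BC, Prop. 4.2.1] give a constant $C>1$ with the following property. For $\gamma\ne1$ close to $1$, all $m$ sufficiently large in terms of $\gamma$, and all $j\ge m$, the inequalities (3.2) hold for $\Lambda_m\oplus Q_{m,j}$. They persist after tensoring with $L'$, as one sees using an orthogonal basis of $L'/\mathbf Q_p$.

With its tensor product norm, $L'\otimes\tilde{\mathbf B}^{(0,1]}$ is a finite product of rings with multiplicative norms. These are the Gauss norms on ramified Witt vectors [FF, §1.4]. The ring $L'\otimes\Lambda_j$ is a product of domains indexed by the embeddings $W(\kappa)\to L'$. The group $H$ permutes transitively the factors of the large ring above a given factor of $L'\otimes\Lambda_j$. They therefore all induce the same multiplicative norm on it.

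We work on one factor of $L'\otimes\Lambda_j$ at a time, and write $E_j$ for its completed fraction field. We take $\gamma$ to fix $\kappa$, so that it preserves each factor.

The inequalities (3.2) hold for $E_j/E_m$. To see this, note that denominators can be taken in $L'\otimes\Lambda_m$, which gives the first inequality. For the second, consider $x/f$ with $x\in L'\otimes Q_{m,j}$. After multiplying numerator and denominator by $\prod_{0<i<p^b}\gamma^if$ for large $b$, we may assume $|\gamma f/f-1|<1/C$. Then $|(\gamma-1)(x/f)|=|(\gamma-1)x|/|f|$. Now pass to completions.

**Step 2: uniform choices of $\gamma$ and $m$.** The triangulated family of Lemma 2.1 is defined at some radius $s=p^{-m_0}$. Restrict one of its graded pieces to the product of $Y$ with the circle of radius $s$. This is an invertible module over a Banach algebra. Choose finitely many sections $g_l$ and dual sections $h_l$ with $\sum h_l(g_l)=1$.

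At the Gauss point of any fibre, some $h_l(g_l)$ has absolute value at least $1$. For that $l$ we have
$$|\gamma g_l/g_l-1|\le\|h_l(\gamma g_l-g_l)\|.$$
By continuity of the action, we can choose $\gamma\neq 1$ close to $1$ so that the right side is less than $1/C$ for every $l$ and every graded piece. Then choose $m\ge m_0$ as in Step 1. Both choices are uniform.

Let $D^s$ be the resulting model of $D_{\rm rig}(V)$. We claim that a basis of $D^s$ is a basis of $V\otimes_{\mathbf Q_p}\tilde{\mathbf B}^{(0,s]}$. Its matrix $\Omega$ with respect to a basis of $V$ is invertible at some radius $s'\le s$. It satisfies $\Omega=\varphi^{-1}(\Omega P)$ with $P\in\mathrm{GL}_n(L'\otimes\mathcal R^{s/p})$. This extends $\Omega^{\pm1}$ to radius $\min(ps',s)$, and iteration proves the claim.

Put $M=\varphi^{-m}(D^{p^{-m}})\subset V\otimes\tilde{\mathbf B}^{(0,1]}$. It is the base change of $\varphi^{-m_0}(D^s)$ to $\Lambda_m$. An $\mathcal O_{L'}$-basis of $T$ defines a $G_K$-invariant norm $\|\cdot\|$ on $V\otimes\tilde{\mathbf B}^{(0,1]}$. By the claim it induces a vector space norm on each $E_j\otimes M$. Lemma 3.2 applies, and multiplication by $\xi^{i/p^j}$ is isometric. Hence, for all $j\ge m$,
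$$x=\sum_i\xi^{i/p^j}x_i\ \text{ with } x_i\in M\quad\Longrightarrow\quad\|x_i\|\le C_n\|x\|. \tag{3.4}$$

We also claim that
$$\text{the operator norm of }\gamma^{p^b}-1\text{ on }M\text{ tends to }0\text{ uniformly as }b\to\infty. \tag{3.5}$$
The field $E_m$ carries a Gauss norm, so a uniform $p$-power $\gamma_1$ of $\gamma$ satisfies $\|\gamma_1-1\|\le1/C$ on $E_m$. The same bound holds on each graded piece of $E_m\otimes M$, because a norm on a line is unique up to a scalar. Therefore $\|(\gamma_1-1)^n\|\le1/C$ on $E_m\otimes M$. Since $\gamma_1^{p^b}-1\in(p,\gamma_1-1)^{b+1}$, we obtain (3.5).

**Step 3: reduction modulo $p$.** Put $W=T/pT$, and give $W\otimes\mathbf C^\flat$ the norm whose unit ball is $W\otimes\mathcal O_{\mathbf C^\flat}$. If $x\in T\otimes\tilde{\mathbf A}^{(0,1]}$, its reduction satisfies $\|\bar x\|\le p\|x\|$. The factor $p$ compares the norms defined by a $\mathbf Z_p$-basis and an $\mathcal O_{L'}$-basis of $T$.

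By [CC], the overconvergent étale module $D^\dagger(T)$ of the $\mathbf Z_p$-representation $T$ has a basis $(x_l)$ that is a basis of $T\otimes\tilde{\mathbf A}^\dagger$. Put $y_l=\varphi^{-j}(x_l)$. For $j$ large, depending on $T$, the following hold:

- $y_l\in\Lambda_j\otimes_{\Lambda_m} M$;
- $\|y_l\|\le2$, because $\limsup_{s\to0}|x|_s\le1$ for $x\in\tilde{\mathbf A}^\dagger$;
- every element of $W$ is a combination of the $\bar y_l$ with coefficients of absolute value at most $2$.

The last point holds because the matrix of $(\bar y_l)$ is $\varphi^{-j}$ of a fixed invertible matrix.

Write $y_l=\sum_i\xi^{i/p^j}y_{l,i}$ with $y_{l,i}\in M$. By (3.4), $\|y_{l,i}\|\le2C_n$. Since $D^\dagger(T)$ is étale, the same decomposition exists integrally, so $y_{l,i}\in\varphi^{-m}D^\dagger(T)$. By (3.3), $y_{l,i}\in T\otimes\tilde{\mathbf A}^{(0,1]}$.

Let $(w_\alpha)$ be the family of elements $\varphi^m(\bar y_{l,i})\in D(W)$. We have shown that there is a uniform integer $c$ with
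$$u^cw_\alpha\in D^+(W),\qquad u^cW\subset\sum_\alpha\mathcal O_{\mathbf C^\flat}w_\alpha .$$
The ring $\mathcal O_{\mathbf C^\flat}$ is faithfully flat over $\mathbf E^+$. It follows that
$$D^+(W)\subset\sum_\alpha u^{-c}\mathbf E^+w_\alpha,\qquad u^{2pc}D^+(W)\subset\varphi^*D^+(W).$$

By (3.5), a uniform $p$-power $\gamma'$ of $\gamma$ satisfies $(\gamma'-1)w_\alpha\in u^{c+1}D^+(W)$. We may also assume $(\gamma'-1)u^{-c}\mathbf E^+\subset u^{c+1}\mathbf E^+$. Then $(\gamma'-1)D^+(W)\subset uD^+(W)$, so $W$ is $(2pc,\gamma')$-bounded. ∎

### 3.3. Proof of Theorem 3.1

Let $J$ be the intersection of the kernels of the maps $R\to\overline{\mathbf Z}_p/p$ given by the representations $r$ in the theorem. We must show that $I\subset\sqrt J$. The punctured spectrum of $R$ is Jacobson, so it suffices to show that $I\subset\mathfrak p$ for each prime $\mathfrak p\supset J$ with $\dim R/\mathfrak p=1$.

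Let $A=\mathbf F'[\![t]\!]$ be the normalization of $R/\mathfrak p$, and let $W_i=(A/t^i)^n$ be the resulting Galois modules. By compactness of $R$, every open ideal containing $J$ contains a finite intersection of the kernels above. So $W_i$ is a subquotient of a finite sum of modules $T/pT$. By Proposition 3.3, all the $W_i$ are $(h,\gamma')$-bounded, with lattices $\mathfrak N_i$, say.

We need a standard observation. If $u^h\mathfrak N\subset\varphi^*\mathfrak N\subset\mathfrak N$, then
$$u^hD^+\subset\mathfrak N\subset D^+. \tag{3.6}$$
Indeed, let $b$ be minimal with $D^+\subset u^{-b}\mathfrak N$. Then $\varphi^*D^+\subset D^+\subset u^{-b-h}\varphi^*\mathfrak N$, so $pb\le b+h$.

Put $\mathfrak M=\varprojlim D^+(W_i)$. It is a compact module over $(\kappa\otimes A)[\![u]\!]$ with commuting actions of $\varphi$ and $\Gamma$. Left exactness of $D^+$ shows that $t$ is injective on $\mathfrak M$ and that $\mathfrak M/t^i$ embeds in $D^+(W_i)$. Applying (3.6) to the images of the $\mathfrak N_{i'}$ for $i'\ge i$, and using compactness, gives
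$$u^hD^+(W_i)\subset\mathfrak M/t^i\subset D^+(W_i). \tag{3.7}$$
In particular $\mathfrak M/t$ is finite free over $\mathbf F_p[\![u]\!]$. So $\mathfrak M$ is finite free over $\mathbf F_p[\![t,u]\!]$, and hence projective over $(\kappa\otimes A)[\![u]\!]$.

By (3.6) and (3.7), for every $b\ge0$ we have
$$u^{(p+2)h}\mathfrak M\subset\varphi^*\mathfrak M,\qquad(\gamma'-1)^{2h+b}\mathfrak M\subset u^b\mathfrak M .$$
Both inclusions can be checked modulo each $t^i$. The first shows that $\mathfrak M[1/u]$ is étale. The second shows that $\Gamma$ acts continuously for the $u$-adic topology, with $A$ discrete.

Thus $\mathfrak M[1/u]$ defines a morphism $\mathrm{Spec}\,A\to\mathcal X$. (The cyclotomic $\mathbf Z_p$-extension is used in [EG2], which is equivalent by Galois descent.) By (3.7), this morphism extends $\mathrm{Spf}\,A\to\mathrm{Spf}\,R\to\mathcal X$. Since $A$ is reduced, it factors through $\mathcal X_{\rm red}$. Hence $I$ maps to zero in $A$. ∎

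## 4. The maximum principle and chains of components

Fix strictly dominant weights $k$, meaning integers $k_{1,\iota}>\dots>k_{n,\iota}$ for each $\iota$. A *$k$-point* is a point $(r,\delta)\in X_{\rm tri}$ with
$$\delta_i|_{\mathcal O_K^\times}=z^{k_i}\chi_i,$$
where the $\chi_i$ are pairwise distinct characters of finite order. By (T3), a $k$-point lies on exactly one component.

**Theorem 4.1.** *For every component $Z$ of $X_{\rm tri}$ and every $\eta>0$, there is a $k$-point on $Z$ with $s(\delta)<s(Z)+\eta$.*

*Proof.* **Step 1: a finite map.** By (3.1), we can choose $f_1,\dots,f_\Delta\in\mathfrak m_R$ such that $I+(f_1,\dots,f_\Delta)$ is $\mathfrak m_R$-primary. Let $\mathbf U$ be the open unit disc and $\mathcal W^0$ the component of $\mathcal W^n$ below $Z$. Then $B=\mathbf U^\Delta\times\mathcal W^0$ is an open polydisc, and $\dim B=\dim Z$ by (T1). We claim that
$$\psi=\big(f_1,\dots,f_\Delta,\ \delta|_{\mathcal O_K^\times},\ a(\delta)^{-1}\big):Z\longrightarrow B\times\mathbf G_m$$
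is finite.

Let $P$ be an affinoid open in the target. On $Z$ we have $|a(\delta)|\le|(\delta_1\cdots\delta_i)(\pi)|\le1$. So the parameters of points of $\psi^{-1}(P)$ lie in an affinoid open $U\subset\mathcal T^n$.

Theorem 3.1 gives $|g|\le|p|^{1/\ell}$ for $g\in I$ at the points of $U_{\rm tri}$ above $U$. By density, this holds at all points of $X_{\rm tri}$ above $U$. The $|f_i|$ are also bounded away from $1$ on $\psi^{-1}(P)$. Hence all elements of $\mathfrak m_R$ are bounded there by one constant less than $1$.

Thus $\psi^{-1}(P)$ is closed in $P\times\mathfrak X\times\mathbf G_m^n$, and it lies over a relatively compact affinoid of $\mathfrak X\times\mathbf G_m^n$. It is therefore affinoid and proper over $P$, and so finite.

It follows that $\Sigma=\psi(Z)$ is a hypersurface. It lies in the region $|y|\ge1$, where $y$ is the last coordinate, so it is closed in $B\times\mathbf A^1$.

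**Step 2: an integral equation for $\Sigma$.** Write $\mathcal O_K^\times=\mu(K)\times\mathbf Z_p^d$, with basis $e_1,\dots,e_d$ for the second factor. On $\mathcal W^0$ use the coordinates $b_{i,l}=(\delta_iz^{-k_i})(e_l)-1$. Write $b$ for the full set of coordinates on $B$.

Exhaust $B\times\mathbf A^1$ by closed polydiscs $P_m$ about the origin, with strictly increasing radii. Choose the radii of $P_m$ in $|L_m^\times|$ for a tame Galois extension $L_m/L$. Tate algebras are factorial, so the ideal of $\Sigma\cap P_m$ is principal over $L_m$.

Its generators with value $1$ at the origin differ by factors $1+g$ with $g(0)=0$ and $\|g\|<1$. Multiply such a generator by an element of $\mathcal O_{L_m}$ of trace $1$ and take the trace. This gives a generator $F_m$ defined over $L$, with $F_m(0)=1$.

For $m'\ge m$, the functions $F_{m'}$ and $F_m$ have the same norm on $P_m$. Since $L$ is locally compact, a subsequence converges coefficientwise, and hence uniformly on every $P_m$, to a function $F$. For $m'\geq m+1$, the functions $F_{m'}/F_{m+1}-1$ vanish at the origin and have norm at most $1$ on $P_{m+1}$. Their norms on $P_m$ are therefore bounded away from $1$. So $F$ defines $\Sigma$.

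The function $F$ has no zero on the open unit polydisc $B\times\{|y|<1\}$, so it has absolute value $1$ there. Consequently
$$F=\sum_{j\ge0}a_j(b)\,y^j,\qquad a_j\in\mathcal O[\![b]\!],\quad a_0\in\mathcal O[\![b]\!]^\times .$$
By the theory of Newton polygons, the least value of $s$ on the fibre of $Z$ over $b$ is
$$\min_{j\ge1}\ \mathrm{val}(a_j(b))/j. \tag{4.1}$$
The fibre is nonempty exactly when this number is finite.

**Step 3: torsion points.** Choose a point of $Z$ with $s<s(Z)+\eta/2$. By (4.1), there is $j\ge1$ such that $a_j=\varpi^\mu g$, with $g\in\mathcal O[\![b]\!]$ nonzero modulo $\varpi$ and $\mathrm{val}(\varpi^\mu)/j<s(Z)+\eta/2$. Put
$$g'=g\prod_{i<i'}(b_{i,1}-b_{i',1}).$$

Substitute $(1+t)^{p^{m_\nu}}-1$ for the $\nu$-th coordinate, where the $m_\nu$ increase sufficiently fast. Modulo $\varpi$ this substitutes $t^{p^{m_\nu}}$. The lexicographically least monomial of $g'\bmod\varpi$ then gives the unique term of lowest degree. So the resulting series in $\mathcal O[\![t]\!]$ is nonzero modulo $\varpi$.

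By Weierstrass preparation, its valuation at $t=\zeta-1$ tends to $0$ as the order of the $p$-power root of unity $\zeta$ grows. We obtain a point $b$ with $\mathrm{val}\,g'(b)<\eta/2$ at which every coordinate is a root of unity minus $1$. The corresponding characters $\chi_i$ have finite order, and they are distinct because $g'(b)\ne0$. Formula (4.1) gives the required point of $Z$ above $b$. ∎

If $\delta$ has weights $k$ and $w=(w_\iota)$ is a tuple of permutations, define $w\delta$ by
$$(w\delta)_i=\delta_i\,z^{(wk)_i-k_i}.$$
If $w\ne1$, strict dominance gives
$$s(w\delta)\le s(\delta)-1. \tag{4.2}$$

Call a $k$-point $(r,\delta)$ *saturated* if $r$ is trianguline with parameter $\delta$. If it is not saturated, (T2) shows that $r$ is trianguline with parameter $w\delta$ for some $w\ne1$. This parameter is regular because the $\chi_i$ are distinct. So $(r,w\delta)\in X_{\rm tri}$, and we call it a *companion* of $(r,\delta)$.

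**Theorem 4.2.** *For every component $Z$ of $X_{\rm tri}$ there are components $Z=Z_0,Z_1,\dots,Z_m$ and $k$-points $x_i\in Z_i$ such that $x_i$ has a companion on $Z_{i+1}$ for $i<m$, and $x_m$ is saturated.*

*Proof.* Given $Z_i$, use Theorem 4.1 to choose $x_i$ with $s(x_i)<s(Z_i)+1/2$. If $x_i$ is saturated, stop. Otherwise let $Z_{i+1}$ be a component through a companion of $x_i$. By (4.2), $s(Z_{i+1})<s(Z_i)-1/2$. Since $s\ge0$, the process stops. ∎

## 5. Two lemmas on de Rham points

We use Berger's dictionary [Be] between triangulations of a potentially semistable representation and stable full flags in its Fontaine module. The parameter of the triangulation has strictly dominant weights exactly when the flag is in general position with respect to every Hodge filtration.

**Lemma 5.1.** *Let $(r,\delta)\in Z$ be a saturated $k$-point. Then $r$ is potentially crystalline, with weights $k$ and inertial type $\bigoplus\chi_i$.*

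*Let $\mathcal C$ be the component through $r$ of the corresponding potentially crystalline lifting space. For $r'\in\mathcal C$, let $\psi_i(r')$ be the character extending $\chi_i$ in the Weil–Deligne representation of $r'$, and put $\delta(r')=(z^{k_i}\psi_i(r'))_i$. Then $(r',\delta(r'))$ is a $k$-point of $Z$.*

*Proof.* The weights are strictly decreasing, and $H^1(G_K,t^jB_{\rm dR}^+)=0$ for $j>0$. So the filtration induced on $B_{\rm dR}^+\otimes r$ splits, and $r$ is de Rham. Its inertial type is $\bigoplus\chi_i$. The monodromy operator commutes with inertia and the $\chi_i$ are distinct, so it vanishes.

The Fontaine modules vary analytically over $\mathcal C$ [Ki1], so $r'\mapsto(r',\delta(r'))$ is a morphism. General position of the flag defined by $\chi_1,\dots,\chi_n$ is a Zariski open condition, and it holds at $r$. Thus a dense subset of $\mathcal C$ maps into $U_{\rm tri}$. So $\mathcal C$ maps into a component of $X_{\rm tri}$ through $(r,\delta)$, which must be $Z$. ∎

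**Lemma 5.2.** *Let $k$ be strictly dominant. For a Zariski dense set of $r$ in the semistable lifting space of weights $k$, there is a parameter $\delta=(z^{k_i}\psi_i)_i$, with the $\psi_i$ unramified, such that*
$$(r,\delta)\in X_{\rm tri},\qquad (r,w\delta)\notin X_{\rm tri}\ \text{ for all } w\ne1.$$

*Proof.* Let $q$ be the cardinality of the residue field of $K$, and let $\Phi$ be the linearized Frobenius, so that $N\Phi=q\Phi N$. Consider the condition that the eigenvalues of $\Phi$ have an ordering $\alpha_1,\dots,\alpha_n$ such that:

1. the $\alpha_i$ are distinct, and $\alpha_j\ne q^{-1}\alpha_i$ for $j>i$;
2. $\prod_{j\in S}\alpha_j\ne\alpha_1\cdots\alpha_i$ whenever $|S|=i$ and $S\ne\{1,\dots,i\}$;
3. the flag defined by this ordering is in general position with respect to the Hodge filtrations.

This is an open condition on the variety of triples $(\varphi,N,\mathrm{Fil})$. We check that it is dense.

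For fixed $N$, the possible $\Phi$ form a coset of the centralizer of $N$, which is irreducible. This coset contains a point satisfying 1 and 2: scale the Jordan blocks of $N$ generically, and list the blocks consecutively, each starting from its kernel. Condition 3 then holds for generic filtrations.

The lifting space is formally smooth over the groupoid of these triples [Ki1, §3.3]. So the condition holds on a dense subset of it.

Let $r$ satisfy the condition. By 1 the flag is $N$-stable, and by 3 it gives a parameter $\delta$ of the stated form. Lemma 2.2 shows that $(r,\delta)\in X_{\rm tri}$.

If $w\ne1$, there is an $i$ with $(w\delta)_1\cdots(w\delta)_i=\delta_1\cdots\delta_i\,z^{-m}$, where $m\ge0$ and $m\ne0$. The corresponding rank one module has no nonzero map to $\mathcal R(\delta_1\cdots\delta_i)$. By 2, it has no nonzero map to any other graded piece of $\wedge^iD_{\rm rig}(r)$. So (T2) excludes $(r,w\delta)$. ∎

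## 6. Automorphy

From now on assume $p\nmid2n$ and $\mathrm{PD}(n,p)$.

### 6.1. The patched eigenvariety

We work in the setting of [BHS1, §3] and [BHS2, §3].

Let $F/F^+$ be a CM extension, unramified at all finite places and split above $p$, with $\zeta_p\notin F$. Let $G/F^+$ be a definite unitary group of rank $n$ that is quasi-split at all finite places. Let $S$ be a finite set of split places containing the set $S_p$ of places above $p$. Fix a place of $F$ above each $v\in S$.

Let $U^p=\prod U_v$ be a sufficiently small tame level, hyperspecial outside $S$. Let $\bar\rho$ be automorphic of this tame level, with $\bar\rho(G_{F(\zeta_p)})$ adequate.

For $v\in S\setminus S_p$, the lifts of $\bar\rho_v$ have bounded conductor. We take $U_v$ so small that every generic representation corresponding to such a lift has a nonzero $U_v$-fixed vector.

Let $R_v$ be the reduced $p$-torsion-free quotient of the lifting ring at $v$. Let $R_{\mathcal S}$ be the universal polarized deformation ring, unramified outside $S$, with these local conditions and multiplier $\varepsilon^{1-n}\delta_{F/F^+}^n$. Put $K_p=\prod_{v\mid p}\mathrm{GL}_n(\mathcal O_{F^+_v})$. We use the following known facts.

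**(P1) Patching** ([CEGGPS, §2], [BHS1, Théorème 3.5]). There are:

- a ring $R_\infty=(\widehat\otimes_{v\in S}R_v)[\![x_1,\dots,x_g]\!]$;
- a power series ring $S_\infty\to R_\infty$ over $\mathcal O$, with augmentation ideal $\mathfrak a$, and a surjection $R_\infty/\mathfrak a\to R_{\mathcal S}$;
- an $R_\infty[G(F^+\otimes\mathbf Q_p)]$-module $M_\infty$ that is finite projective over $S_\infty[\![K_p]\!]$.

If $\Pi_\infty$ is the Banach dual of $M_\infty$, then $\Pi_\infty[\mathfrak a]$ is the completed cohomology localized at $\bar\rho$, compatibly with $R_{\mathcal S}$.

Let $\sigma^\circ$ be a lattice in a finite-dimensional locally algebraic representation $\sigma$ of an open subgroup $K'\subset K_p$. It gives a finite $R_\infty$-module $M_\infty(\sigma^\circ)$ that is finite free over $S_\infty$. Its fibre at a point $y$ of the generic fibre is dual to $\mathrm{Hom}_{K'}(\sigma,\Pi_\infty[\mathfrak m_y])$.

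**(P2) The eigenvariety** ([BHS1, Théorème 3.21]). Let $\delta^\natural$ be the twist of $\delta$ by the modulus character and by $(1,\varepsilon,\dots,\varepsilon^{n-1})$ at each $v\mid p$. Let $X_p$ be the set of $(y,\delta)$ such that $\delta^\natural$ is an eigencharacter of Emerton's Jacquet module $J_B(\Pi_\infty[\mathfrak m_y]^{\rm an})$. Then $X_p$ is a union of components of
$$\mathfrak X^p\times\prod_{v\mid p}X_{\rm tri}(\bar\rho_v)\times\mathbf U^g, \tag{6.1}$$
where $\mathfrak X^p$ is the product of the generic fibres of the $R_v$ for $v\in S\setminus S_p$.

**(P3) Companion points** ([BHS2, Theorem 5.5]). Let $\delta$ be locally algebraic with strictly dominant weights. If $(y,w\delta)\in X_p$ for some $w$, then $(y,\delta)\in X_p$.

**(P4) Prescribed lifts** ([BLGG, Theorem A.4.1], the version of [BLGGT, Theorem 4.4.1] for adequate image). Suppose $\bar\rho$ has an automorphic lift that is potentially diagonalizable above $p$. Choose a component of the lifting space at each $v\in S\setminus S_p$. At each $v\mid p$, choose a potentially diagonalizable component of a potentially crystalline lifting space of regular weight. Then $\bar\rho$ has an automorphic lift, unramified outside $S$, lying on all the chosen components.

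We also use base change between $G$ and $\mathrm{GL}_n$ [La], and local–global compatibility [BLGGT, Theorem 2.1.1].

**Theorem 6.1.** *The patched eigenvariety $X_p$ is the whole of (6.1).*

For $n\in\{2,3\}$ and $p>n$, this proves the modularity conjecture of [BHS1, §3.6] at these tame levels.

*Proof.* We first check the hypothesis of (P4), by a standard argument with types.

For each $v\mid p$, choose $n$ distinct characters of $\mathcal O_{F^+_v}^\times$ of $p$-power order. Let $(J_v,\chi_v)$ be the associated principal series type [Ro], and let $J_v^1$ be the pro-$p$ Sylow subgroup of $J_v$. Since $\prod J_v^1$ is pro-$p$, the representation $\bar\rho$ occurs in the mod $\varpi$ forms of weight zero and level $U^p\prod J_v^1$. Since $\chi_v\equiv1\bmod\varpi$, it also occurs in characteristic zero with character $\prod\chi_v$.

The local components above $p$ of the resulting automorphic representation contain $(J_v,\chi_v)$ up to a tame twist. They are therefore principal series with distinct inertial characters. So its Galois representation is potentially crystalline of minimal weight, and is potentially diagonalizable by $\mathrm{PD}(n,p)$.

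Now fix the weights $k_{i,\iota}=1-i$. Let
$$\mathcal Z=\mathcal C^p\times\prod_{v\mid p}Z_v\times\mathbf U^g$$
be a component of (6.1). For each $v$, choose a chain as in Theorem 4.2 that starts at $Z_v$. Let $m_v$ be its length and $x_v\in Z_v$ its first $k$-point. We prove that $\mathcal Z\subset X_p$ by induction on $\sum m_v$.

*Suppose all $m_v=0$.* Lemma 5.1 attaches to $x_v$ a potentially crystalline component $\mathcal C_v$ of minimal weight. It is potentially diagonalizable by $\mathrm{PD}(n,p)$. By (P4) there is an automorphic lift $\rho$ lying on $\mathcal C^p$ and on every $\mathcal C_v$. By our choice of $U^p$, it occurs in $\Pi_\infty[\mathfrak a]$, at a point $y$.

Its locally algebraic vectors are algebraic twists of irreducible principal series. Their Jacquet modules contain every ordering of the inducing characters. Hence $(y,(\delta(\rho_v))_v)\in X_p$. By Lemma 5.1 this point lies on $\mathcal Z$.

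It lies on no other component of (6.1). Above $p$ this follows from (T3). Away from $p$ it follows from genericity of the local components [BLGGT, Lemma 1.3.2]. So $\mathcal Z\subset X_p$ by (P2).

*Suppose $m_{v_0}>0$.* Choose $y^p\in\mathcal C^p$ lying on no other component of $\mathfrak X^p$. Then $x=(y^p,(x_v)_v,0)$ lies only on $\mathcal Z$.

Replace $x_{v_0}$ by its companion on the next component of the chain. The resulting point is in $X_p$ by induction. So $x\in X_p$ by (P3), and $\mathcal Z\subset X_p$ by (P2). ∎

### 6.2. Semistable representations of arbitrary weight

Now let $k$ be any strictly dominant weights at the places above $p$. Let $R_\infty^{k}$ and $R_{\mathcal S}^{k}$ be the quotients obtained by imposing the semistable lifting rings of weights $k$.

**Theorem 6.2.** *The ring $R_{\mathcal S}^{k}$ is finite over $\mathcal O$, and all its $\overline{\mathbf Q}_p$-points are automorphic.*

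*Proof.* Let $V_\lambda$ be the algebraic representation of highest weight $\lambda_i=k_i+i-1$. View it as a representation of the Iwahori subgroup $\mathrm{Iw}\subset K_p$, and put $M=M_\infty(V_\lambda^\circ)$.

Let $y$ be a point of $R_\infty^k[1/p]$ whose components above $p$ satisfy Lemma 5.2, with parameter $\delta$. By Theorem 6.1, $(y,\delta)\in X_p$. Let $x$ be a corresponding eigenvector in the Jacquet module, viewed in $\Pi_\infty[\mathfrak m_y]^{\rm an}$. It is a highest weight vector of weight $\lambda$.

Let $\alpha$ be a simple root at some embedding. If $X_{-\alpha}^{\langle\lambda,\alpha^\vee\rangle+1}x$ were nonzero, it would be an eigenvector in the Jacquet module with character $(s_\alpha\delta)^\natural$ [Em, §4.4]. Lemma 5.2 and (P2) exclude this.

So all these vectors vanish, and $x$ is locally $V_\lambda$-algebraic. The smooth admissible representation $\mathrm{Hom}_{\mathfrak g}(V_\lambda,\Pi_\infty[\mathfrak m_y]^{\rm an})$ therefore has an unramified character in its Jacquet module. It thus has a nonzero Iwahori-fixed vector, which means that $y\in\mathrm{Supp}\,M$.

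These points $y$ are Zariski dense in the spectrum of the $\mathcal O$-flat ring $R_\infty^k$. Hence $\mathrm{Spec}\,R_\infty^k\subset\mathrm{Supp}\,M$, and so
$$\mathrm{Spec}\,R_{\mathcal S}^k\subset\mathrm{Supp}(M/\mathfrak aM).$$
The module $M/\mathfrak aM$ is finite over $\mathcal O$ and is dual to a space of classical automorphic forms. Both assertions follow. ∎

*Proof of Theorem B and of the automorphy statement in Theorem C.* We make the usual reductions [CHT, §4.4; BLGGT, §§2.2–2.3]. Twist $\rho$ and an automorphic lift of $\bar\rho$ by algebraic characters with the same reduction, so that both have multiplier $\varepsilon^{1-n}\delta_{F/F^+}^n$.

Then make a soluble CM base change, linearly disjoint from $\overline F^{\ker\bar\rho}(\zeta_p)$, after which we are in the setting of §6.1 and $\rho$ is semistable above $p$. Theorem 6.2 shows that the restriction of $\rho$ is automorphic. Automorphy descends by [BLGGT, Lemma 2.2.2]. ∎

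## 7. The Breuil–Mézard conjecture

We deduce the conjecture by the method of [Ki2, GK, EG1]. Types are normalized compatibly with local–global compatibility; other conventions differ by duals and twists.

**Globalization.** Fix $\bar r$. By [EG2, §6.4] and [EG1, Appendix A and §5], there is a $\bar\rho$ as in §6.1 such that $F_v^+\cong K$ and $\bar\rho_v\cong\bar r$ for all $v\mid p$. We may take $S=S_p\cup\{v_1\}$, where all lifts of $\bar\rho_{v_1}$ are unramified and $R_{v_1}$ is formally smooth. We take $U_{v_1}$ to be the pro-unipotent radical of an Iwahori subgroup.

Fix $v_0\mid p$. At the other places above $p$, fix a regular potentially crystalline type with nonzero lifting ring $R_0$ and lattice $\sigma_0^\circ$. The functor
$$\mathcal M(W)=M_\infty\Big(W\otimes\bigotimes_{v\mid p,\ v\ne v_0}\sigma_0^\circ\Big)$$
is exact on finite $\mathcal O$-modules $W$ with a continuous action of $\mathrm{GL}_n(\mathcal O_K)$.

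Let $W$ be a lattice in $\sigma^?(\lambda,\tau)$. By local–global compatibility at each finite level of the patching construction, $R_\infty$ acts on $\mathcal M(W)$ through
$$\bar R_\infty=\Big(R_{\bar r}^{?,\lambda,\tau}\ \widehat\otimes\ R_0^{\widehat\otimes(|S_p|-1)}\ \widehat\otimes\ R_{v_1}\Big)[\![x_1,\dots,x_g]\!].$$
This is the argument of [CEGGPS, Lemma 4.18], which applies equally to semistable types.

If $\bar R_\infty=0$, then $\mathcal M(W)=0$ and formula (7.1) below is trivial. Otherwise $\bar R_\infty$ is reduced, $\mathcal O$-flat and equidimensional of dimension $\dim S_\infty$. So $\mathcal M(W)$ is a maximal Cohen–Macaulay module over it.

**The generic rank.** We claim that $\mathcal M(W)$ has rank $n!$ on every component of $\bar R_\infty$.

Fix a component $\mathcal C$, and let $R_{\mathcal C}$ be the quotient of $R_{\mathcal S}$ that it defines. Following Khare and Wintenberger, we show that $R_{\mathcal C}$ has a point in characteristic zero. We have $\dim R_{\mathcal C}\ge1$ by [BLGGT, Prop. 1.5.1].

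Choose a soluble base change that preserves the hypotheses of §6.1 and makes the inertial types above $p$ trivial. By [BLGGT, Lemma 1.2.3], $R_{\mathcal C}$ is finite over a semistable deformation ring for the larger field. That ring is finite over $\mathcal O$ by Theorem 6.2. So $R_{\mathcal C}$ is finite over $\mathcal O$, and it has a $\overline{\mathbf Q}_p$-point $y$. By §6.2 this point is automorphic.

The local Weil–Deligne representations at $y$ are generic, so $y$ is a regular point of $\bar R_\infty[1/p]$ [Al, Theorem D]. Hence $\mathcal M(W)$ is free at $y$. Its rank is the dimension of the corresponding space of classical forms.

The automorphic representation occurs with multiplicity one [La]. The types above $p$ occur in its local components with multiplicity one [EG2, Theorem 8.2.1]. Its component at $v_1$ is an irreducible unramified principal series, whose $U_{v_1}$-invariants have dimension $n!$. This proves the claim.

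**Multiplicities.** Take all multiplicities of $R_\infty/\varpi$-modules in dimension $\dim S_\infty-1$. The claim gives
$$e(\mathcal M(W)/\varpi)=n!\;e(\bar R_\infty/\varpi)=c\cdot e\big(R_{\bar r}^{?,\lambda,\tau}/\varpi\big), \tag{7.1}$$
where $c=n!\,e(R_0/\varpi)^{|S_p|-1}>0$ does not depend on $(?,\lambda,\tau)$.

Put $\mu_\sigma(\bar r)=e(\mathcal M(\sigma))/c\in\mathbf Q_{\ge0}$. Exactness of $\mathcal M$ turns (7.1) into the formula of Theorem A. The numerical statement for all $\bar r$ implies the statement for cycles on the Emerton–Gee stack, by evaluating at a general point of each component of $\mathcal X_{\rm red}$ [EG2, §8.3]. This completes the proof of Theorem C.

Finally, let $n\in\{2,3\}$. The potentially crystalline equations in minimal weight already determine the $\mu_\sigma(\bar r)$ uniquely over $\mathbf Q$, and their solution is integral ([GK, Theorem A and §4.5]; [BLL, Theorem 1.3 and Remark 1.4]). So our $\mu_\sigma(\bar r)$ are these integers. This completes the proof of Theorem A. ∎
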